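\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Real}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\numberwithin{equation}{section}

\begin{document}
\title[Curvature of collapsing manifolds]{Curvature of collapsing manifolds with bounded Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a complete $n$-manifold with $|\Ric|\le n-1$, the $L^2$ norm of the curvature on a unit ball is bounded by a fixed power of the inverse volume of the ball. This holds in every dimension, with no assumption on the topology. The main step is a codimension four theorem that needs no noncollapsing hypothesis: a limit space that is a volume cone and splits off $n-3$ lines is Euclidean. As an application, the curvature energy of every complete Ricci-flat manifold grows at most polynomially.
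\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a complete Riemannian manifold of dimension $n\ge4$ and let $p\in M$. The regularity theory of Einstein metrics was built on three hypotheses:
\begin{enumerate}
\item $|\Ric|\le n-1$;
\item $\Vol B_1(p)\ge v>0$;
\item the curvature tensor is bounded in an integral norm.
\end{enumerate}
Under their scale-invariant versions on an end, Bando, Kasue and Nakajima \cite{BKN} constructed ALE coordinates, and Wang and Yin \cite{WY} identified the leading term of the metric. In that setting, $1/v$ is comparable to the order of the group at infinity.

For the $L^2$ norm, (3) is now known to follow from (1) and (2). Cheeger and Naber \cite{CN15} proved the codimension four conjecture and, for $n=4$, the estimate
\begin{equation}\label{eqn:JN}
\int_{B_1(p)}|\Rm|^2\le C(n,v).
\end{equation}
Jiang and Naber \cite{JN} proved \eqref{eqn:JN} in all dimensions. The constant comes from compactness arguments with $v$ fixed, so these results say nothing about its size as $v\to0$.

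Work on the collapsing case has replaced (2) by other hypotheses. In dimension four, Cheeger and Tian \cite{CT} assumed small energy, Sun and Zhang \cite{SZ} studied hyperk\"ahler metrics of bounded energy, and Ozuch \cite{Oz} compared the energy with the second Betti number. These works rely on the Chern--Gauss--Bonnet formula, and the theorem of \cite{CT} fails in higher dimensions \cite{GJ}. In general dimensions, Naber and Zhang \cite{NZ} obtained regularity when the local fundamental group has maximal rank.

\subsection{The main results}

We show that the constant in \eqref{eqn:JN} grows polynomially in $1/v$, in every dimension. Let $r_h\le1$ denote the harmonic radius.

\begin{thm}\label{thm:main}
For each $n\ge4$ there are constants $C$ and $N$ with the following property. If $(M^n,g)$ is complete, $|\Ric|\le n-1$ and $v=\Vol B_1(p)$, then
\begin{equation}\label{eqn:main}
\int_{B_1(p)}|\Rm|^2\le Cv^{-N}.
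\end{equation}
If $M$ is orientable, then moreover
\begin{equation}\label{eqn:mink}
\Vol\{x\in B_1(p):\ r_h(x)<s\}\le Cv^{-N}s^4\qquad\text{for }0<s\le1.
\end{equation}
\end{thm}

\begin{rem}
A power of $v$ is necessary. The product of $\Real^{n-4}$ with a sufficiently concentrated Gibbons--Hawking space with $l$ centers has $v\sim1/l$ and energy $\sim l$. Our exponent $N$ is not explicit, and we do not know the optimal one. The proof uses \cite{CN15} but not \eqref{eqn:JN}.
\end{rem}

Rescaling gives an estimate for all complete Ricci-flat manifolds.

\begin{cor}
If $(M^n,g)$ is complete and Ricci-flat, then for all $r>0$,
\[
\int_{B_r(p)}|\Rm|^2\le Cr^{n-4}\Big(\frac{r^n}{\Vol B_r(p)}\Big)^N .
\]
In particular, the energy has polynomial growth, of degree bounded in terms of $n$. If $M$ is ALE with group $\Gamma$, the left side is at most $C|\Gamma|^Nr^{n-4}$.
\end{cor}

The geometric input is the following theorem. In the noncollapsed case it is due to Cheeger and Naber.

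\begin{thm}\label{thm:cone}
Let $(X,d,\mathfrak m,x)$ be a pointed measured Gromov--Hausdorff limit of complete oriented $n$-manifolds with $\sup|\Ric|\to0$ and normalized volume. Assume that $\mathfrak m(B_r(x))=cr^n$ for all $r>0$, and that $X$ splits off $\Real^{n-3}$. Then the sequence does not collapse, and $X=\Real^n$.
\end{thm}

\subsection{Idea of the proofs}

Two collapsed spaces have to be excluded in Theorem \ref{thm:cone}. The first is $\Real^{n-2}\times[0,\infty)$. We take a good slice in the sense of \cite{CN15} and show that, being an oriented surface, it cannot come to an end at any scale.

The second is $\Real^{n-3}\times[0,\infty)$ with the measure $\rho^2\,dz\,d\rho$. The collapsed fibers would grow linearly in $\rho$, as the spheres in $\Real^3$ do, but they look like circles or tori. The curvature may be unbounded near every point, so no fibration theorem is available. We rescale at the size of the fiber, in the spirit of Kapovitch and Wilking \cite{KW}. There we construct local harmonic one-forms and add up their Bochner formulas. The local errors are much larger than the main term, but they cancel in the sum.

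Theorem \ref{thm:cone} makes the analysis of nearly conical regions independent of the volume. We use it to prove a packing estimate whose constants depend only on $n$. The plan of that proof, an induction on scales together with a harmonic map that stays nondegenerate at most points, is taken from \cite{NV,JN,CJN}. Theorem \ref{thm:main} then follows by induction on the logarithm of the volume ratio.

Section \ref{sec:facts} collects the tools. The two spaces are excluded in Sections \ref{sec:bdry} and \ref{sec:half}. Section \ref{sec:pack} contains the packing estimate, and Section \ref{sec:proof} the proof of Theorem \ref{thm:main}.

\section{Some analytic facts}\label{sec:facts}

\subsection{Notations}

From now on $M$ is complete and oriented, $|\Ric|\le n-1$, and
\[
k=n-4,\qquad m=n-2 .
\]
Constants $C,c>0$ depend only on $n$ unless indicated. For a ball $B$ of radius $r$, set
\[
J(f,B)=\fint_B|\nabla f|^2,\qquad H(f,B)=r^2\fint_B|\nabla^2f|^2 .
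\]
We freely use volume doubling, the Poincar\'e inequality on balls, the maximal function estimate, the Cheng--Yau estimate, the mean value and weak Harnack inequalities, and the Bochner formula with the cutoff functions of \cite{CC96}. None of these needs a lower volume bound.

If $r\le1$ and $B_{2r}(x)\ne M$, Laplacian comparison shows that the solution $T\in H^1_0(B_r(x))$ of $\Delta T=-1$ satisfies $0\le T\le Cr^2$. By duality,
\begin{equation}\label{eqn:L1}
\fint_{B_r(x)}|f|\le Cr^2\fint_{B_r(x)}|\Delta f|\qquad\text{for }f\in H^1_0(B_r(x)).
\end{equation}

Let $V(r)$ be the volume of the $r$-ball in hyperbolic $n$-space, and define
\[
\theta(x,r)=\log\frac{\Vol B_r(x)}{V(r)}-r^2,\qquad E_L(x,r)=\theta(x,r/L)-\theta(x,Lr).
\]
By the Bishop--Gromov inequality, $\theta$ decreases in $r$, and it tends to $0$ as $r\to0$. For $L\ge2$ we have $r^2|\Ric|\le CE_L(x,r)$.

By \cite{And}, there is $w_0>0$ such that $\theta(x,r)\ge-2w_0$ implies $r_h\ge cr$ on $B_{cr}(x)$. In harmonic coordinates the metric is then bounded in $W^{2,p}$ for every $p<\infty$. We write
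\[
r_x=\sup\{r\le1:\ \theta(x,r)\ge-2w_0\}.
\]

\subsection{Two estimates}

\begin{lem}\label{lem:ell}
Suppose that $r_h\ge c_1r$ on $B_r(x)$ and that $\Delta f=na$ is constant. Then $D=\nabla^2f-ag$ satisfies
\[
\sup_{B_{r/2}}|D|^2+r^2\fint_{B_{r/2}}|\nabla D|^2\le C(c_1)\Big(\fint_{B_r}|D|^2+r^2\sup|\Ric|^2\sup|\nabla f|^2\Big).
\]
\end{lem}
\begin{proof}
Commuting derivatives gives $\Delta D=\Rm*D+\nabla(\Ric*\nabla f)+a\Ric*g$. Here $\Rm$ is bounded in every $L^p$, and $|a|r\le C\sup|\nabla f|$. The interior estimates for equations in divergence form apply.
\end{proof}

The point of the next lemma is that it is linear in $E$. Estimates of this type appear in \cite{Col,CJN}.

\begin{lem}\label{lem:b}
If $E=E_{100}(x,r)$ is small, there is a function $b_x$ on $B_{20r}(x)$ with $\Delta b_x=2n$, $|\nabla b_x|\le Cr$ and
\[
|b_x-d_x^2|\le CE^{1/(n+1)}r^2,\qquad \fint_{B_{20r}(x)}|\nabla^2b_x-2g|^2\le CE .
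\]
\end{lem}
\begin{proof}
Rescale so that $r=1$ and normalize the measure. Put $u=d_x^2$. The measure $\lambda=2n+CE-\Delta u$ is nonnegative on $B_{80}$, and
\[
\lambda(B_t)=(2n+CE)\Vol B_t-2t\operatorname{Area}(\partial B_t)\quad\text{for a.e. }t.
\]
Integrating over $40<t<80$ gives $\lambda(B_{40})\le CE$.

Solve $\Delta b=2n$ with $b-u\in H^1_0(B_{40})$. Then $|b|\le C$, and \eqref{eqn:L1} gives $\int|b-u|\le CE$. Integration by parts gives $\int|\nabla(b-u)|^2\le CE$. On $B_{35}$ we have $|\nabla b|\le C$. This yields the pointwise bound, and also $\int_{B_{35}}P^2\le CE$ for $P=|\nabla b|^2-4b$.

By the Bochner formula, $\Delta P=2|\nabla^2b-2g|^2+O(E)$. Let $\chi(t)$ be a cutoff equal to $1$ for $t\le25^2$ and to $0$ for $t\ge30^2$. With $\psi=2n\chi'+4t\chi''$,
\[
\int\chi(b)\Delta P=\int\psi(b)P+\int\chi''(b)P^2 .
\]
Let $\Psi$ be the primitive of $\psi$ that vanishes for large $t$. Then $\int\psi(b)|\nabla b|^2=-2n\int\Psi(b)$, while
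\[
\int4b\,\psi(b)=\int\psi(u)|\nabla u|^2+O(E)=-\int\Psi(u)\Delta u+O(E)=-2n\int\Psi(b)+O(E).
\]
Hence $\int\psi(b)P=O(E)$.
\end{proof}

\subsection{Limit spaces}

A \emph{limit space} is a limit $(X,d,\mathfrak m,x)$ of complete oriented $n$-manifolds with $\sup|\Ric|\to0$ and normalized volume. It is an $\mathrm{RCD}(0,n)$ space, and its tangent cones are again limit spaces. We use the following known facts.

\begin{enumerate}[(L1)]
\item \cite{CC96,Gi} Suppose that there are maps to $\Real^l$, defined on larger and larger balls, whose Laplacians are constants tending to zero and whose Gram matrices tend to $I$ in $L^1_{loc}$. Then $X=\Real^l\times K$ with a product measure, $K$ is $\mathrm{RCD}(0,n-l)$, the maps converge to the projection, and their Hessians tend to zero in $L^2_{loc}$. Conversely, every isometric splitting is approximated by such maps, which may be chosen harmonic.
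\item \cite{DG,CN13} A point $o$ of an $\mathrm{RCD}(0,l)$ space, $l\ge3$, is a \emph{vertex} if $\mathfrak m(B_r(o))=cr^l$ for all $r$. In that case the space is either a half-line with density $t^{l-1}$, or a metric measure cone over an $\mathrm{RCD}(l-2,l-1)$ space. It can be written as $\Real^j\times C(Y)$ so that the vertices form the set $\Real^j\times\{o\}$. They all have the same constant $c$.
\item \cite{CC97,CN15,And} If the sequence collapses, then $X$ has Hausdorff dimension at most $n-1$. If it does not, the volumes converge and the singular set has codimension at least four. In the latter case, if $X$ splits off $\Real^{n-3}$, then $X$ is a flat manifold and the convergence is $C^{1,\alpha}$.
\item \cite{KL} An RCD space of Hausdorff dimension less than two is a point, a line, a half-line, a circle or an interval. On a circle, the lower Ricci bound cannot be positive, and the density is constant if the bound is zero.
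\item \cite{AH} Functions bounded in $H^1$ subconverge in $L^2_{loc}$. If their Laplacians are bounded in $L^2$, the convergence is strong in $H^1_{loc}$. Dirichlet problems converge on balls of generic radius. A harmonic function on a ball of $X$ is, on any smaller ball, a strong $H^1$ limit of harmonic functions.
\end{enumerate}

A harmonic map $u:B\to\Real^l$ is an \emph{$\eps$-splitting map} if $|\nabla u|\le1+\eps$, $\fint_B|\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab}|^2<\eps^2$ and $H(u^a,B)<\eps^2$. The slicing theorem of \cite{CN15} has no volume hypothesis.

\begin{thm}[Cheeger--Naber]\label{thm:slice}
For each $\eps>0$ there is $\delta>0$ with the following property. Let $\Ric\ge-\delta$ and let $u:B_2(p)\to\Real^{n-2}$ be a $\delta$-splitting map with $u(p)=0$. Then, for all $s$ in the unit ball outside a set of measure $\eps$, the slice $u^{-1}(s)$ is nonempty, and for every $x\in u^{-1}(s)\cap B_1(p)$ and $r\le1/2$ there is $A\in GL(n-2)$ such that $Au$ is an $\eps$-splitting map on $B_r(x)$.
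\end{thm}

\section{Absence of boundary}\label{sec:bdry}

\begin{prop}\label{prop:bdry}
No limit space is isometric to $\Real^m\times[0,\infty)$.
\end{prop}

\begin{proof}
Suppose that $(M_i,p_i)$ converges to this space, based at the origin. Let $u_i$ be harmonic maps converging to the projection. Apply Theorem \ref{thm:slice} at the radii $1$ and $20$. We obtain slices $\Sigma_i=u_i^{-1}(s_i)$ that meet $B_2(p_i)$, such that a linear transformation of $u_i$ is an $o(1)$-splitting map on $B_r(x)$ for all $x\in\Sigma_i\cap B_{20}(p_i)$ and $r\le1$. Letting $r\to0$ shows that $\Sigma_i$ is a smooth surface there.

Let $x_i\in\Sigma_i\cap B_{10}(p_i)$ and $r_i\to0$. After rescaling by $r_i^{-1}$, a subsequence converges to $\Real^m\times K$. A linear transformation of $u_i-s_i$ converges to the projection, and $\Sigma_i$ converges to a closed set $S\subset\{0\}\times K$. By (L3) and (L4), $K$ is a point, a one-dimensional manifold, or an oriented flat surface.

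{\bf Step 1.} $K$ is not compact.

Choose $\gamma>0$ so that, if the unit ball of a product $\Real^m\times K'$ of length spaces is $2\gamma$-close to the Euclidean $m$-ball, then $\diam K'\le1$. Call $B_r(x)$ \emph{thin} if it is $\gamma r$-close to the Euclidean $m$-ball of radius $r$, and put $\Lambda=10/\gamma$. By compactness, for large $i$, every $x\in\Sigma_i\cap B_{10}(p_i)$ and every $r\le1/\Lambda$, thinness of $B_r(x)$ implies thinness of $B_{\Lambda r}(x)$.

If $K$ were compact, $B_{Cr_i}(x_i)$ would be thin for some $C$. Iterating, we would find a thin ball of radius between $1/\Lambda$ and $1$. This is impossible in the half-space.

{\bf Step 2.} For $x\in\Sigma_i$, let $h(x)$ be the supremum of the $r\le1$ with the following property: for each $t\le r$, the set $\Sigma_i\cap\bar B_t(x)$ contains two points at distance at least $3t/2$. For fixed $i$, $h$ is locally bounded below. Put
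\[
\mu_i=\inf_{\Sigma_i\cap B_{10}(p_i)}\frac{h(x)}{10-d(p_i,x)}>0 .
\]
Suppose first that $\mu_i$ stays away from zero. The limit of $\Sigma_i$ is a closed subset of a half-line $\{s\}\times[0,\infty)$, and it meets $\bar B_2$. Its lowest point violates the lower bound on $h$.

Hence $\mu_i\to0$. Choose $x_i$ where the quotient is at most $2\mu_i$, and blow up at the scale $r_i=h(x_i)$. For each $R$, we have $h\ge r_i/3$ on $\Sigma_i\cap B_{Rr_i}(x_i)$ when $i$ is large.

If $K$ is a line or a half-line, it follows that every point of $S$ is a limit of points of $S$ from both sides. So $K$ is a line and $S=K$. If $K$ is a surface, it is a plane or a cylinder by Step 1. The convergence is then $C^1$, and again $S=K$. In both cases $S$ contains a line through the base point. Therefore $h(x_i)\ge2r_i$ for large $i$, a contradiction.
\end{proof}

\section{The half-space with quadratic weight}\label{sec:half}

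\begin{prop}\label{prop:half}
The space $\Real^{n-3}\times[0,\infty)$ with the measure $\rho^2\,dz\,d\rho$ is not a limit space.
\end{prop}

We assume the contrary and drop the index $i$ of the sequence. Integrals use the normalized volume. The symbol $o(1)$ refers to $i\to\infty$ and is uniform over the points considered.

\subsection{Boxes}

By (L1) and Lemma \ref{lem:b}, there is a map $y=(y^1,\dots,y^m)$ on a large ball that converges to $(z,\frac12(|z|^2+\rho^2))$. It satisfies $|\nabla y|\le C$ and
\[
\nabla^2y^a=\delta_{am}\,g+D^a,\qquad \operatorname{tr}D^a=0,\qquad\int|D|^2=o(1).
\]
Its Gram matrix $G$ converges in $L^2$ to $G_0(y)$, where $G_0^{ab}=\delta^{ab}$ and $G_0^{am}=y^a$ for $a,b<m$, and $G_0^{mm}=2y^m$. The function $f=|G-G_0(y)|$ satisfies $|\nabla f|\le C|D|$.

Let $U$ be a ball of small radius $r_0$ whose center converges to $(0,1)$. On $10U$ we have $G_0=I+O(r_0)$. The radius $r_0$ is fixed at the end, and the constants $C$ do not depend on it. For $x\in3U$ define
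\[
\eps(x)=\max\{d(x,x')\le r_0:\ |y(x')-y(x)|\le d(x,x')/4\}.
\]
Since $y$ converges to a chart, $\sup\eps=o(1)$. Since $m<n$, the function $\eps$ has a positive lower bound for each $i$.

Let $q(x)$ be the supremum, over $\eps(x)\le r\le r_0$, of the average of $f$ with the weight $(1-d(x,\cdot)/r)_+$. Choose $\eta\to0$ so slowly that $\int(f^2+|D|^2)=o(\eta^2)$. We call $x$ \emph{good} if $q(x)\le\sqrt\eta$.

\begin{lem}\label{lem:box}
(a) After rescaling by $\eps(x)^{-1}$ at good points $x$, a subsequence converges to $\Real^m\times K$. The rescaled $y$ converges to a linear map with Gram matrix $G_0(y(x))$, and its Hessian tends to zero in $L^2_{loc}$. The space $K$ is a circle or a flat torus, with constant density and $0.9\le\diam K\le2$.

(b) If $x$ is good and $d(x,x')\le10^9\eps(x)$, then $\eps(x)/3\le\eps(x')\le3\eps(x)$, and
\[
q(x')\le Cq(x)+o(\eta),\qquad|q(x)-q(x')|\le C\eps(x)\inf_{B_{\eps(x)}(x)}\mathcal M|D| ,
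\]
where $\mathcal M$ is the maximal function.
\end{lem}
\begin{proof}
By (L1), $y$ splits off $\Real^m$ in every blow-up at $x$ with scale at least $\eps(x)$. At the scale $\eps(x)$, the definition of $\eps$ says that the largest distance from the base point in $K$ lies in $[0.9,1]$. Proposition \ref{prop:bdry}, applied to a tangent cone, shows that $K$ is not an interval. Now (a) follows from (L3) and (L4).

If $\eps(x')/\eps(x)$ stays bounded, the limit in (a) shows that it lies in $[1/3,3]$. If it were unbounded, the blow-up at $x$ with scale $\eps(x')$ would have a second factor of diameter at least $0.9$, contradicting the definition of $\eps(x)$.

The first bound on $q$ follows from doubling. For the second, corresponding weights of radius $r$ differ by $C\eps(x)/r$. By the Poincar\'e inequality, the two averages differ by at most $C\eps(x)\fint_{B_{Cr}(x)}|\nabla f|$.
\end{proof}

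Choose a maximal family of good points $x_j\in2U$ such that the balls $B_{\eps_j}(x_j)$ are disjoint, where $\eps_j=\eps(x_j)$. Every good point of $2U$ lies in some $B_{4\eps_j}(x_j)$. Write $l\sim j$ if $d(x_j,x_l)\le10^8\eps_j$. Each $j$ has boundedly many such neighbors. Put
\[
v_j=\Vol B_{\eps_j}(x_j),\qquad e_j=\int_{B_{10^9\eps_j}(x_j)}|D|^2 .
\]
Then $\sum e_j=o(1)$ and $\eps_j^2e_j=o(v_j)$.

We next attach to each $j$ a number $a_j$ that distinguishes circles from tori. Suppose that the unnormalized volume of $B_{\eps_j}(x_j)$ is at least $\sigma_0\eps_j^n$. By (L3), the fiber of $y$ through $x_j$ is then a nearly flat torus, and we set
\[
a_j=\max(10^{-3},\operatorname{Area}/\diam^2).
\]
Otherwise we set $a_j=10^{-3}$. The constant $\sigma_0$ is chosen so small that $a_l=10^{-3}$ for all neighbors $l$ of an index of the second kind.

Let $\xi=\xi_a\nabla y^a$ be the horizontal lift of a constant vector of length at most $C\eps_j$. Its flow changes the metric of the fibers at the rate $2\xi_mg+2\xi_aD^a$. The oscillation of $\xi_m$ on a fiber is at most $C\eps_j^2\sup|D|$. So the flow is a homothety up to a factor $1+O(\eps_j\sup|D|)$, and Lemma \ref{lem:ell} gives
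\[
|a_j-a_l|^2\le C\eps_j^2\big(e_j/v_j+o(1)\big)\qquad\text{for }l\sim j.
\]

Let $\Theta_j$ be a fixed Lipschitz function of $q(x_j)/\eta$, equal to $1$ if $q\le\eta$ and to $0$ if $q\ge2\eta$. Let $\phi$ be a Lipschitz function with $\phi=0$ on $[0,\frac1{200}]$ and $\phi=\pi/2$ on $[\frac1{100},\infty)$. Define
\[
\omega_{1,j}=\Theta_j\cos\phi(a_j),\qquad\omega_{2,j}=\Theta_j\sin\phi(a_j).
\]
By Lemma \ref{lem:box}(b) and the $L^2$ bound for $\mathcal M$,
\begin{equation}\label{eqn:dir}
\sum_{j}\sum_{l\sim j}\eps_j^{-2}|\omega_{d,j}-\omega_{d,l}|^2v_j=o(1),\qquad d=1,2.
\end{equation}

Finally we need a partition of unity. Let $\varphi$ be a bump function on $\Real^m$, equal to $1$ on $\{|s|\le100\}$ and supported in $\{|s|\le200\}$. Let $\varphi_j=\varphi((y-y(x_j))/\eps_j)$ on $B_{300\eps_j}(x_j)$, extended by zero, and let $\psi_j=\varphi_j/\sum_l\varphi_l$.

We use these functions only near points $x_j\in\frac32U$ with $\Theta_j>0$. On the ball $B_{10^8\eps_j}(x_j)$ around such a point, all points are good and $\sum\psi_l=1$. On that ball each $\psi_l$ is a function of $y$, with derivatives of order $s$ bounded by $C\eps_j^{-s}$. The set where $q\ge c\eta$ has measure $o(1)$. Hence $\sum\Theta_j^2\psi_j\to1$ in measure on $U$.

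\subsection{Harmonic forms on a box}

An affine map $K\to\Real/\mathbb Z$ is uniformly approximated by circle-valued maps on $B_{10^8\eps_j}(x_j)$ with bounded Lipschitz constants, after rescaling. These maps determine a class in $H^1$ of the ball.
\begin{itemize}
\item If $a_j\ge1/400$, then $K$ is a torus. We let $V_{2,j}$ be the plane spanned by these classes.
\item If $a_j\le1/50$, then $K$ is a circle or a thin torus. The nonconstant affine map of least gradient is unique up to sign and translation. We let $V_{1,j}$ be the line spanned by its class.
\end{itemize}
These spaces agree on overlaps. If $\omega_{d,j}>0$, then $V_{d,l}$ is defined for all $l\sim j$. We give $V_{d,j}$ the norm of the corresponding parallel forms on $K$, which is well defined up to a factor $1+o(1)$. We now fix $d$ and omit it from the notation.

For a closed one-form $\alpha$, put $\alpha_a=\langle\alpha,\nabla y^a\rangle$ and $\alpha^\perp=(\alpha_1,\dots,\alpha_m)$. Define
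\[
\cN(\alpha,B)=\int_B\big(|\nabla\alpha|^2+\eps_j^{-2}|\alpha^\perp|^2\big).
\]
For $20\le R\le10^7$, $B=B_{R\eps_j}(x_j)$ and any function $h$, we have
\begin{equation}\label{eqn:exact}
\int_B|\nabla h|^2\le C\eps_j^2\,\cN(dh,B).
\end{equation}
Otherwise, by the Poincar\'e inequality and (L5), normalized functions would converge to a harmonic function with $|\nabla h|=1$ that depends only on the compact factor $K$.

Let $\cN_j$ be the sum, over an orthonormal basis of $V_j$, of the infimum of $\cN(\alpha,B_{10^6\eps_j}(x_j))$ over the representatives $\alpha$ of the class. Put
\[
Q_j=\cN_j+v_j+e_j,\qquad B_j=B_{10^4\eps_j}(x_j).
\]
Replace the circle-valued maps above by harmonic ones with the same boundary values. By (L5), applied to local lifts, their differentials converge strongly to the parallel forms. By the Bochner formula, their Hessians tend to zero. Therefore
\begin{equation}\label{eqn:small}
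\eps_j^2Q_j=o(v_j).
\end{equation}

\begin{lem}\label{lem:gauge}
Let $\kappa>0$. For large $i$, the space $V_j$ has a basis of closed and coclosed forms $\alpha_j^1,\dots,\alpha_j^d$ on $B_j$, orthonormal for $\fint_{B_j}\langle\cdot,\cdot\rangle$, each of which satisfies
\[
|\alpha|\le C,\qquad\int_{B_j}|\nabla\alpha|^2\le CQ_j,\qquad\eps_j^{-2}\int_{B_j}|\alpha^\perp|^2\le\kappa Q_j+C(\kappa)e_j .
\]
The constant $C$ does not depend on $\kappa$.
\end{lem}
\begin{proof}
Take a nearly optimal representative of a unit class. Add $dh$, where $h\in H^1_0$ is chosen to make the sum coclosed. On the ball of half the radius we obtain a harmonic form $\alpha$ with $\cN(\alpha)\le CQ_j$. By \eqref{eqn:exact} and \eqref{eqn:small}, it converges to the parallel form, so it is bounded in the interior. This proves the lemma unless $e_j/Q_j$ is small. By a contradiction argument, we may assume that $e_j=o(Q_j)$.

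Put $\sigma^2=\eps_j^2Q_j/v_j$, so that $\eps_j\le\sigma=o(1)$. Rescale the metric and $y$ by $\eps_j^{-1}$, and normalize the measure. In $L^2$, the tensors $\nabla\alpha$, $\alpha^\perp$ and $\nabla^2y$ are then $O(\sigma)$, and the traceless part of $\nabla^2y$ is $o(\sigma)$. Hence the functions $\alpha_a/\sigma$ are bounded in $H^1$ and converge to functions $A_a$. We have
\begin{gather*}
\Delta\alpha_a=2\langle\nabla\alpha,\nabla^2y^a\rangle+2\Ric(\alpha,\nabla y^a)=O(\sigma^2)\quad\text{in }L^1,\\
\langle\nabla\alpha_a,\nabla y^b\rangle-\langle\nabla\alpha_b,\nabla y^a\rangle=\nabla^2y^a(\nabla y^b,\alpha)-\nabla^2y^b(\nabla y^a,\alpha)=o(\sigma)\quad\text{in }L^2 .
\end{gather*}
Moreover $\int\langle\alpha,\nabla\psi(y)\rangle=0$ for compactly supported $\psi$.

Make a linear change so that the limit of $y$ is an orthonormal coordinate system. The three relations say that each $A_a$ is harmonic, that $\partial_bA_a=\partial_aA_b$, and that $\sum\partial_aA_a$ has mean zero over $K$. Thus $A_a=\partial_ah$ for some $h$, and $\Delta h$ is a function on $K$ of mean zero. After subtracting a function on $K$, we may assume that $h$ is harmonic, with dimensional bounds in the interior.

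By (L5), $h$ is a strong limit of harmonic functions $h_i$. On $B_j$, the form $\alpha-\sigma\,dh_i$ is harmonic and bounded, its covariant derivative is $O(\sigma)$, and its normal components are $o(\sigma)$. It remains to orthonormalize by a matrix $I+o(1)$.
\end{proof}

Put $P_j=\frac1d\sum_s\alpha_j^s\otimes\alpha_j^s$, and let $|\nabla\alpha_j|^2$ denote the average of $|\nabla\alpha_j^s|^2$ over $s$.

\begin{lem}\label{lem:patch}
Let $x_j\in\frac32U$ and $\omega_j>0$. Then
\begin{equation}\label{eqn:patch}
\cN_j\le C\sum_{l\sim j}\Big(\int\psi_l|\nabla\alpha_l|^2+\kappa Q_l+C(\kappa)e_l\Big).
\end{equation}
If the supports of $\psi_j$ and $\psi_l$ meet, then
\begin{equation}\label{eqn:P}
\int_{\operatorname{supp}\psi_j}|P_j-P_l|^2\le C\eps_j^2(Q_j+Q_l).
\end{equation}
\end{lem}
\begin{proof}
Let $S$ be the sum in \eqref{eqn:patch}, and let $\alpha_0$ represent a unit class of $V_j$. On $B_{90\eps_l}(x_l)$, where $\psi_l\ge c$, this class is represented by a bounded combination $\alpha_0+dg_l$ of the forms $\alpha_l^s$. This combination has $\cN\le CS$.

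The Euclidean balls $b_l=B_{10\eps_l}(y(x_l))$ cover the Euclidean ball of radius $2\cdot10^6\eps_j$ about $y(x_j)$, and so do the concentric balls of half the radius. The nerve of this cover of a convex set is contractible, and it has boundedly many vertices.

Suppose that $b_l$ meets $b_{l'}$ and $\eps_l\le\eps_{l'}$. Apply \eqref{eqn:exact} on $B_{20\eps_l}(x_l)$ to the harmonic function $g_l-g_{l'}$. On $y^{-1}(b_l)$, its gradient is at most $C\eps_j(S/v_j)^{1/2}$, and it differs from a constant $c_{ll'}$ by at most $C\eps_j^2(S/v_j)^{1/2}$. The numbers $c_{ll'}$ form a cocycle on the nerve up to the same error. After adding constants to the $g_l$, we may therefore take $c_{ll'}=0$. Gluing the $g_l$ with a partition of unity in $y$ gives a representative with $\cN\le CS$. This proves \eqref{eqn:patch}.

For \eqref{eqn:P}, write $\alpha_j^s=\sum_tA_{st}\alpha_l^t+dh^s$ on $B_{300\eps_j}(x_j)$, with a bounded constant matrix $A$. By \eqref{eqn:exact}, the $L^2$ norm of $dh^s$ is at most $C\eps_j(Q_j+Q_l)^{1/2}$. By the Poincar\'e inequality, the Gram matrices of both bases equal $I$ up to the same error. Hence $A$ is orthogonal up to the corresponding error.
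\end{proof}

\subsection{Proof of Proposition \ref{prop:half}}

Let $\chi=\zeta(y)^2$ be a smooth bump function supported in $U$, and put $\zeta_j=\zeta(y(x_j))$. Subscripts on $\chi$ and $\psi$ below denote derivatives in $y$.

{\bf Step 1.} The inequality on one box.

Let $\alpha=\alpha_j^s$ and $\psi=\chi\psi_j$. The tensor $\alpha\otimes\alpha-\frac12|\alpha|^2g$ is divergence free. Together with the Bochner formula, this gives
\[
\int\psi\big(|\nabla\alpha|^2+\Ric(\alpha,\alpha)\big)=\int\nabla^2\psi(\alpha,\alpha)
=\int\big(\psi_{ab}\alpha_a\alpha_b+\psi_m|\alpha|^2+\psi_aD^a(\alpha,\alpha)\big).
\]
We have $|\psi|+\eps_j|\psi_a|+\eps_j^2|\psi_{ab}|\le C\zeta_j^2+O(\eps_j^2)$. By \eqref{eqn:small}, the part $O(\eps_j^2)$ contributes only $o(v_j)$ to the errors below. Let $\mathcal R_j$ denote any quantity bounded by
\[
C(\kappa+r_0)\zeta_j^2Q_j+C(\kappa)e_j+o(v_j).
\]
The Ricci term is of this kind, and so is the term with $\psi_{ab}$, by Lemma \ref{lem:gauge}.

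The Poincar\'e inequality gives $\int_{B_j}(|\alpha|^2-1)^2\le C\eps_j^2Q_j$. Also $\fint_{B_j}|G-I|^2\le Cr_0^2$. Hence
\[
\int\psi_m(|\alpha|^2-1)=\int\langle\nabla\psi,\nabla y^m\rangle(|\alpha|^2-1)+\mathcal R_j
=-2\int\psi\,\nabla\alpha(\nabla y^m,\alpha)+\mathcal R_j .
\]
Since $\nabla\alpha$ is symmetric, the Cauchy--Schwarz inequality gives
\[
\tfrac34|\nabla\alpha|^2+2\nabla\alpha(\nabla y^m,\alpha)\ge-\tfrac23\big(|\nabla y^m|^2|\alpha|^2+\alpha_m^2\big).
\]
The integral of the right side against $\psi$ is $-\frac23\int\psi+\mathcal R_j$. Averaging over $s$, we obtain
\begin{equation}\label{eqn:onebox}
\frac14\int\psi|\nabla\alpha_j|^2-\frac23\int\psi\le\int\psi_m+\int\psi_a\langle D^a,P_j\rangle+\mathcal R_j .
\end{equation}

{\bf Step 2.} Summation.

We multiply \eqref{eqn:onebox} by $\omega_{d,j}^2$ and sum over $d$ and $j$. Set
\[
\mathcal I=\sum\omega_j^2\int\chi\psi_j|\nabla\alpha_j|^2,\qquad\mathcal Q=\sum\zeta_j^2\omega_j^2Q_j .
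\]
Multiply \eqref{eqn:patch} by $\zeta_j^2\omega_j^2\le2\zeta_l^2\omega_l^2+2|\zeta_j\omega_j-\zeta_l\omega_l|^2$. By \eqref{eqn:dir} and \eqref{eqn:small}, the differences contribute $o(1)$. For small $\kappa$ this yields
\begin{equation}\label{eqn:Q}
\mathcal Q\le C\Big(\mathcal I+\int\chi\Big)+o(1).
\end{equation}

Consider the terms containing $D$. Those in which the derivative falls on $\chi$ add up to $o(1)$. Since $\sum\psi_l=1$ and $\sum\partial_a\psi_j=0$, the others add up to
\[
\sum_{j,l}\int\chi\psi_l\,\partial_a\psi_j\,\langle D^a,\omega_j^2P_j-\omega_l^2P_l\rangle .
\]
By \eqref{eqn:dir}, \eqref{eqn:P} and $\sum e_j=o(1)$, this is $o(1)(1+\mathcal Q)^{1/2}$.

In the same way, \eqref{eqn:dir} shows that the terms $\int\psi_m$ add up to $\int\chi_m+o(1)$. The limit measure is a multiple of $\rho\,dy$, and $\partial\rho/\partial y^m=1/\rho$. Therefore
\[
\int\chi_m=-\int\chi\rho^{-2}+o(1)=-(1+O(r_0))\int\chi+o(1).
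\]
Altogether, using \eqref{eqn:Q},
\[
\frac14\mathcal I+\frac13\int\chi\le\big(C(\kappa+r_0)+o(1)\big)\Big(\mathcal I+\int\chi\Big)+o(1).
\]
This is false for small $\kappa$ and $r_0$ and large $i$. \qed

\subsection{Proof of Theorem \ref{thm:cone}}

If the sequence does not collapse, then $X$ is a smooth cone by (L3), so $X=\Real^n$.

Suppose that it collapses, and write $X=\Real^{n-3}\times X'$. The measure is a product, so $X'$ is an $\mathrm{RCD}(0,3)$ space with a vertex. By Proposition \ref{prop:half}, it is not a half-line. By (L2) and (L3), it is a cone over an $\mathrm{RCD}(1,2)$ space of dimension one, and this space is an interval by (L4). A tangent cone at a boundary point then contradicts Proposition \ref{prop:bdry}. \qed

\begin{cor}\label{cor:ns}
There is $\delta_1\in(0,\frac1{100})$ with the following property. Put $L=1/\delta_1$. If $E_L(x,r)\le\delta_1$ and $\theta(x,r)<-w_0$, then $B=B_r(x)$ is \emph{non-splitting}: every $(k+1)$-dimensional space of harmonic functions on $B$, modulo constants, contains a nonconstant $f$ with $H(f,B)\ge\delta_1J(f,B)$.
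\end{cor}
\begin{proof}
Otherwise we obtain a limit space with a vertex $x$, and $n-3$ harmonic functions whose Gram matrix converges to $I$ on the unit ball. The tangent cone at $x$ is the space itself, so the space splits off $\Real^{n-3}$. Theorem \ref{thm:cone} and volume convergence give $\theta(x,r)\to0$.
\end{proof}

\section{A packing estimate}\label{sec:pack}

\begin{prop}\label{prop:pack}
There are $L_1$, $C_*$ and $\delta_2>0$, depending only on $n$, with the following property. Let $B_{s_i}(x_i)$ be finitely many disjoint balls with $x_i\in B_r(p)$, $s_i\le r$,
\[
\theta(x_i,s_i/L_1)<-w_0\quad\text{and}\quad\theta(x_i,s_i/L_1)-\theta(x_i,L_1r)\le\delta_2 .
\]
Then $\sum s_i^k\le C_*r^k$.
\end{prop}

\subsection{Harmonic functions on non-splitting balls}

Let $\sigma(x,r)$ be the infimum of $H(\ell,B_r(x))$ over the harmonic maps $\ell:B_r(x)\to\Real^k$ with $\fint\langle\nabla\ell^a,\nabla\ell^b\rangle=\delta^{ab}$. For $k=0$ it is zero.

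\begin{lem}\label{lem:indep}
There is $C_1$ such that the following holds for $0<\alpha<1$ and $E\le\delta(\alpha)$. Let $Y\subset B_{5r}(x)$ contain more than $C_1\alpha^{1-k}$ points at mutual distances at least $\alpha r$, and assume that $E_L(y,r)\le E$ on $Y$. Then there are $y_0,\dots,y_k\in Y$ with
\begin{equation}\label{eqn:indep}
J\Big(\sum_{a=1}^kt_a(b_{y_a}-b_{y_0}),B_r(x)\Big)\ge c(\alpha)r^2|t|^2\qquad\text{for all }t\in\Real^k .
\end{equation}
In particular, $\sigma(x,r)\le C(\alpha)E$.
\end{lem}
\begin{proof}
Let $r=1$, and let $y,y'\in Y$ be at distance $d\ge\alpha$. The harmonic function $f=b_y-b_{y'}$ satisfies $f(y')-f(y)\ge d^2$. By the gradient estimate, $J(f,B_{15}(x))\ge cd^2$. Its Hessian is $O(\sqrt E)$ in $L^2$, so the Poincar\'e inequality gives $J(f,B_1(x))\ge c^2d^2$ for some $c>0$.

Thus the vectors $\nabla b_y$ of the separated points are bounded and $c\alpha$-separated in $L^2(B_1(x))$. At most $C_1\alpha^{1-k}$ of them lie within $c\alpha/4$ of an affine subspace of dimension less than $k$. So we can choose $y_0,\dots,y_k$ successively, with each $\nabla b_{y_a}$ at distance at least $c\alpha/4$ from the affine span of the previous ones.
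\end{proof}

Suppose that $B$ is non-splitting, and that $\ell:B\to\Real^k$ is harmonic, with mean Gram matrix close to $I$ and with $H(\ell,B)$ small. Given a harmonic function $f$, choose $a\in\Real^k$ so that $f'=f-a\cdot\ell$ is orthogonal to the components of $\ell$ for $J$. The definition of non-splitting, applied to the span of $\ell$ and $f'$, gives $H(f')\ge\frac12\delta_1J(f')$. Hence, on $B$,
\begin{equation}\label{eqn:proj}
|a|^2\le CJ(f),\qquad J(f-a\cdot\ell)\le C\big(H(f)+H(\ell)J(f)\big).
\end{equation}

\begin{lem}\label{lem:decay}
There are $\gamma,\delta_3>0$ with the following property. Assume that $B_t(x)$ is non-splitting for $\gamma r\le t\le r$, and that $r^2+\sigma(x,r)\le\delta_3$. Then every harmonic function $u$ on $B_r(x)$ satisfies
\[
H(u,B_{\gamma r})\le\tfrac14H(u,B_r)+C\sigma(x,r)J(u,B_r).
\]
\end{lem}
\begin{proof}
Rescale so that $r=1$, and let $\ell$ nearly attain $\sigma(x,1)$. Here $o(1)$ refers to $\delta_3\to0$ with $\gamma$ fixed. Then \eqref{eqn:proj} applies on $B_t$ for all $\gamma\le t\le1$, with $H(\ell,B_t)=o(1)$. For $t\le1/2$ put
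\[
M_t=\min_a\sup_{B_t}|\nabla(u-a\cdot\ell)|^2,
\]
and let $f=u-a\cdot\ell$ attain it. For $t\ge4\gamma$, the mean value inequality and \eqref{eqn:proj} give
\[
M_{t/8}\le CH(f,B_{t/4})+o(1)M_t .
\]
The function $W=M_t-|\nabla f|^2$ is nonnegative on $B_t$, and $\Delta W\le-2|\nabla^2f|^2+o(1)M_t$. A cutoff function and the weak Harnack inequality give
\[
H(f,B_{t/4})\le C\inf_{B_{t/8}}W+o(1)M_t\le C(M_t-M_{t/8})+o(1)M_t .
\]
Therefore $M_{t/8}\le(1-c)M_t$. Iterating, and using \eqref{eqn:proj} on $B_1$,
\[
M_{2\gamma}\le C\gamma^c\big(H(u,B_1)+H(\ell,B_1)J(u,B_1)\big).
\]
Finally, the Bochner formula gives $H(u,B_\gamma)\le CM_{2\gamma}+C(\gamma)H(\ell,B_1)J(u,B_1)$. It remains to choose $\gamma$ small.
\end{proof}

\begin{lem}\label{lem:gram}
Let $t_j=\gamma^jt_0$ with $t_0\le1$ and $B_{2t_0}(x)\ne M$. Let $u$ be a harmonic map near $\bar B_{t_0}(x)$ with $|\nabla u|\le C$, and let $G$ be its Gram matrix. Put $h_j=H(u,B_{t_j})+t_j^2$. If $\Sigma=\sum_{j\le l}h_j\le1$, then
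\[
\Big|\fint_{B_{t_l}}G-\fint_{B_{t_0}}G\Big|\le C\sqrt\Sigma .
\]
\end{lem}
\begin{proof}
Let $G_j$ be the harmonic replacement of $G$ in $B_{t_j}(x)$. Since $|\Delta G|\le C(|\nabla^2u|^2+1)$, \eqref{eqn:L1} gives $\fint_{B_{t_j}}|G-G_j|\le Ch_j$. By the mean value and Poincar\'e inequalities,
\[
|G_{j+1}(x)-G_j(x)|\le C(h_j+h_{j+1}),\qquad\Big|G_j(x)-\fint_{B_{t_j}}G\Big|\le C\sqrt{h_j}.
\]
Sum the first inequality over $j$, and use the second for $j=0$ and $j=l$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:pack}}

Take $L_1=100L/\gamma$ and $\delta_2\le\delta_1$. By Corollary \ref{cor:ns}, $B_t(x_i)$ is non-splitting for $\gamma s_i\le t\le100r$. Let $\mu=\sum s_i^k\delta_{x_i}$. We write $s_x$ for the radius of an atom $x$. By disjointness, $s_y\le d(x,y)$ for distinct atoms $x,y$.

We show by induction on the scale that
\begin{equation}\label{eqn:ind}
\mu(B_t(x))\le C_2t^k\qquad\text{for all atoms }x\text{ and }s_x\le t\le2r.
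\end{equation}
This proves the proposition. The constants are chosen in the order $\beta$, $C_2$, $\delta_2$, where $\beta\le30^{-k}$ appears below.

Assume \eqref{eqn:ind} for all radii up to $R/2$, and rescale so that $R=1$. A covering argument gives $\mu(B_t(x))\le CC_2t^k$ for $s_x\le t\le30$. Suppose that $\mu(B_1(x_0))>C_2$ for an atom $x_0$ with $s_{x_0}\le1$.

{\bf Step 1.} Call $B_t(x)$ \emph{heavy} if $s_x\le t\le30$ and $\mu(B_t(x))\ge\beta C_2t^k$. We claim that a heavy ball satisfies
\[
\sigma(x,t)\le C(\beta)\bar E(x,t),\qquad\text{where }\bar E(x,t)=\fint_{B_t(x)}E_L(y,t)\,d\mu(y)\le\delta_2 .
\]
The atoms with $E_L(y,t)\le2\bar E$ carry at least half of the mass. Let $\alpha=\min(\beta/8C_1,1/60)$. The atoms with $s_y>\alpha t$ carry at most $C\alpha^{-n}t^k$, which is at most a quarter of the mass if $C_2$ is large. By the induction hypothesis, the remaining atoms contain at least $\frac\beta4\alpha^{-k}$ points that are $\alpha t$-separated. Now apply Lemma \ref{lem:indep}.

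In particular, $B_{30}(x_0)$ is heavy. It therefore carries a normalized harmonic map $u$ to $\Real^k$ with $H(u)\le C(\beta)\delta_2$. On $B_{15}(x_0)$ we have $|\nabla u|\le C$.

{\bf Step 2.} Let $t_j=10\gamma^j$. For an atom $x\in B_1(x_0)$, let $t(x)$ be the first $t_j$ such that $B_{t_j}(x)$ is not heavy. Put $S(x)=\sum_{t_j>t(x)}\bar E(x,t_j)$. By Fubini's theorem and the monotonicity of $\theta$,
\[
\int_{B_1(x_0)}S\,d\mu\le\frac C\beta\int_{B_{11}(x_0)}\ \sum_{t_j\ge s_y}E_L(y,t_j)\,d\mu(y)\le C(\beta)\delta_2C_2 .
\]
Discard a set of atoms of mass at most $\beta C_2$, so that $S\le C(\beta)\delta_2$ on the others. For these, Lemma \ref{lem:decay} gives
\[
\sum_{t_j\ge t(x)}H(u,B_{t_j}(x))\le C(\beta)\delta_2 .
\]
By Lemma \ref{lem:gram}, for $t(x)\le t\le10$ the mean Gram matrix of $u$ on $B_t(x)$ is close to $I$, and $H(u,B_t(x))$ is small. Both errors tend to zero with $\delta_2$.

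{\bf Step 3.} Let $x\ne x'$ be two remaining atoms with $d=d(x,x')\ge t(x)$. Apply Lemma \ref{lem:b} at the scale $d$, and apply \eqref{eqn:proj} on $B_{4d}(x)$ with $f=b_x-b_{x'}$ and $\ell=u$. We find $a$ with $|a|\le Cd$ and $|\nabla(f-a\cdot u)|\le d/4$ on $B_{2d}(x)$. Since $f(x')-f(x)\ge d^2$,
\[
|u(x)-u(x')|\ge c\,d(x,x'),
\]
with $c$ independent of $\beta$. For $k=0$ this says that no such pair exists.

Comparing volumes in $\Real^k$, we conclude that the atoms with $t(x)<s_x$ have total mass at most a dimensional constant $C_0$.

For the other atoms, $\mu(B_{t(x)}(x))<\beta C_2t(x)^k$. Select among them greedily, in order of decreasing $t(x)$. We obtain a cover by balls $B_{t(x)}(x)$ whose centers satisfy $d(x,x')\ge\max(t(x),t(x'))$. As before, $\sum t(x)^k\le C_0$ over this cover. Altogether
\[
\mu(B_1(x_0))\le\beta C_2+C_0+C_0\beta C_2 .
\]
This is at most $C_2$ if $\beta$ is small and $C_2$ is large, a contradiction. \qed

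\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Away from the vertices}

\begin{lem}\label{lem:side}
Given $\alpha,\delta,c_0>0$, there are $\Lambda\ge100L_1$ and $E_0,\rho_1,\gamma_1>0$ with the following property. Let $y_0,\dots,y_k\in B_{5r}(x)$ satisfy \eqref{eqn:indep} and $E_\Lambda(y_a,r)\le E\le E_0$. Let $z\in B_{5r}(x)$ satisfy $\theta(z,c_0r)>\theta(y_0,r)+\delta$. Then, for $E^{1/4n}\le\rho\le\rho_1$,
\begin{equation}\label{eqn:gain}
\theta(z,\rho r)\ge\min\big(-w_0,\ \theta(z,r)+\gamma_1\log(1/\rho)\big).
\end{equation}
If moreover $\theta(z,\rho r)\ge-w_0$, then
\begin{equation}\label{eqn:curv}
\int_{B_{c\rho r}(z)}|\Rm|^2\le CE\rho^{-2}r^k .
\end{equation}
The constants may depend on $\alpha$, $\delta$ and $c_0$.
\end{lem}
\begin{proof}
Let $r=1$. Put $b_a=b_{y_a}$, $D_a=\nabla^2b_a-2g$ and $G_{ab}=\langle\nabla b_a,\nabla b_b\rangle$. The function $G_{ab}-2(b_a+b_b)$ has gradient $O(|D|)$. So it is within $C\sqrt E$ of a constant $c_{ab}$ in the $L^2$ mean on $B_{10}(x)$. We claim that
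\[
G^0_{ab}=2(b_a+b_b)(z)+c_{ab}\ge cI
\]
if $\Lambda$ is large and $E_0$ is small.

If not, pass to a limit. By (L2), it is a cone $\Real^j\times C(Y)$, and by \eqref{eqn:indep} the $y_a$ converge to affinely independent vertices. The point $z$ does not converge to a vertex, because of the assumption on $\theta(z,c_0)$. Hence the $k+1$ gradients $\nabla d_{y_a}^2$ are linearly independent at $z$. Their Gram matrix is the limit of $G^0$, which proves the claim.

For $E^{1/4n}\le t\le1$ we have $Et^{-n}\le t^2$, so
\[
\fint_{B_t(z)}\big(|G-G^0|^2+|D|^2\big)\le Ct^2 .
\]
Let $T\in H^1_0(B_{2t}(z))$ solve $\Delta T=2n$. Then $J(T,B_t)+H(T,B_t)\le Ct^2$. The $k+1$ harmonic functions $b_a-T$ therefore show that $B_t(z)$ fails to be non-splitting, as long as $t$ is below a small constant $\rho_2$.

Suppose that $\theta(z,\rho)<-w_0$. Corollary \ref{cor:ns} gives $E_L(z,t)>\delta_1$ for all $\rho\le t\le\rho_2$. Summing over disjoint ranges of scales,
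\[
\theta(z,\rho)\ge\theta(z,1)+c\log(1/\rho)-C .
\]
This gives \eqref{eqn:gain} if $\rho_1$ is small.

If $\theta(z,\rho)\ge-w_0$, apply Lemma \ref{lem:ell}. On $B_{c\rho}(z)$ we obtain $G\ge cI$ pointwise, and $\int|\nabla D|^2\le CE\rho^{-2}$ for the Riemannian volume. The tensor $\Rm(\cdot,\cdot)\nabla b_a$ is an antisymmetrization of $\nabla D_a$. So $|\nabla D|$ bounds all components of $\Rm$ with one argument in the span of the $\nabla b_a$, which has dimension $n-3$. On the three-dimensional complement, the remaining components are determined by these and by $\Ric$. Hence $|\Rm|\le C(|\nabla D|+|\Ric|)$, and \eqref{eqn:curv} follows.
\end{proof}

\subsection{The induction}

Fix $0<s\le1$, and consider the measure
\[
\nu=\big(|\Rm|^2+s^{-4}1_{\{r_x<s\}}\big)\,dV_g .
\]
Put $\delta=\min(\delta_2,w_0)/4$ and $c_0=1/(100L_1)$. Let $\alpha=10^{-j_0}$, where the integer $j_0$ depends only on $n$ and is fixed in Step 2. Let $\Lambda,E_0,\rho_1,\gamma_1$ be given by Lemma \ref{lem:side}. We may assume that $\gamma_1\log(1/\rho_1)\ge\delta$ and $E_0^{1/4n}\le\rho_1<1$.

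Let $\Phi(w)$ be the supremum of $r^{-k}\nu(A)$ over all $r\le1/\Lambda$ and all Borel sets $A$ with
\[
\diam A\le r\qquad\text{and}\qquad\theta(\cdot,\Lambda r)\ge-w\ \text{ on }A .
\]
By the choice of $w_0$, we have $\Phi(2w_0)\le A_0$ for a dimensional constant $A_0\ge1$. We claim that, for large $N$,
\begin{equation}\label{eqn:Phi}
\Phi(w)\le A_0e^{Nw}\qquad\text{for all }w\ge0 .
\end{equation}
Let $w>2w_0$, assume \eqref{eqn:Phi} up to $w-\delta$, and let $A$ and $r$ be as above. All constants below are independent of $N$ and $w$.

{\bf Step 1.} A tree.

Put $r_j=10^{-j}r$ and
\[
F_j=\{y\in A:\ \theta(y,r_j/\Lambda)\le-w+\delta\}.
\]
These sets decrease, and they are empty for large $j$. If $F_0$ is empty, then $\nu(A)\le C\Phi(w-\delta)r^k$, which is enough. Otherwise let $Z_j$ be a maximal $r_j$-separated subset of $F_j$.

A \emph{node} is a pair $Q=(z_Q,j)$ with $z_Q\in Z_j$, and we put $r_Q=r_j$. Its parent is a nearest point of $Z_{j-1}$. All descendants of $Q$ lie in $B_{2r_j}(z_Q)$, and every node of a later generation within $r_j/3$ of $z_Q$ descends from $Q$. So the balls $B_{r_Q/6}(z_Q)$ of incomparable nodes are disjoint.

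Let $\Pi(Q)$ be the maximum of $\sum r_{Q'}^k$ over the families of mutually incomparable nodes among $Q$ and its descendants. Proposition \ref{prop:pack} gives
\[
r_Q^k\le\Pi(Q)\le C_3r_Q^k,
\]
where $C_3$ depends only on $C_*$. In particular, each generation satisfies $\sum r_Q^k\le Cr^k$. Define
\[
\mu(Q)=\Pi(Q)-\sum_{Q'\text{ child of }Q}\Pi(Q')\ge0 .
\]
Then $Q$ and its descendants have total $\mu$-mass $\Pi(Q)$.

{\bf Step 2.} The defect of a node.

Let $Q'$ be $Q$ or one of its descendants. Put $e(Q',Q)=1$ if $Q'$ is fewer than $j_0$ generations below $Q$, and $e(Q',Q)=E_\Lambda(z_{Q'},r_Q)$ otherwise. Define
\[
e(Q)=r_Q^{-k}\sum_{Q'}\mu(Q')\,e(Q',Q).
\]
For fixed $Q'$, the monotonicity of $\theta$ gives $\sum_Qe(Q',Q)\le C$. Hence
\begin{equation}\label{eqn:sum}
\sum_Qe(Q)\,r_Q^k\le Cr^k .
\end{equation}

Suppose that $e(Q)\le E_0/4$, where we may assume $E_0\le\min(1,\delta(\alpha))$. Consider the nodes $Q'$ that are at least $j_0$ generations below $Q$ and satisfy $e(Q',Q)\le4e(Q)$. They have mass at least $r_Q^k/2$. So they lie below at least $\alpha^{-k}/2C_3$ different nodes of the $j_0$-th generation under $Q$. Their centers therefore contain $c\alpha^{-k}/C_3$ points that are $\alpha r_Q$-separated.

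We fix $j_0$ so that this number exceeds $C_1\alpha^{1-k}$. Lemma \ref{lem:indep} then provides points $y_0,\dots,y_k$ that satisfy \eqref{eqn:indep} on $B_{r_Q}(z_Q)$, with
\[
E_\Lambda(y_a,r_Q)\le4e(Q),\qquad\theta(y_0,r_Q)\le-w+\delta .
\]

{\bf Step 3.} Decomposition of $A$.

For $z\in A$, take the largest $j$ with $d(z,Z_j)\le3r_j$, and assign $z$ to a node of generation $j$ within this distance. This divides $A$ into sets $A_Q$. If $Q$ has generation $j$, then $d(A_Q,F_{j+1})\ge2r_{j+1}$. In particular, $A_Q$ does not meet $F_{j+1}$, and so
\begin{equation}\label{eqn:crude}
\nu(A_Q)\le C\Phi(w-\delta)\,r_Q^k .
\end{equation}

Call $Q$ \emph{exceptional} if $e(Q)>E_0/4$, or if $A_Q$ contains a point $z'_Q$ with $\theta(z'_Q,c_0r_Q)\le-w+2\delta$. The nodes of the first kind satisfy $\sum r_Q^k\le Cr^k$ by \eqref{eqn:sum}.

For nodes of the second kind, consider the balls $B_{r_Q/100}(z'_Q)$. By the distance estimate above, two of them are disjoint if their generations differ by at least two. Each meets boundedly many of the others. They thus split into boundedly many disjoint families, and Proposition \ref{prop:pack} again gives $\sum r_Q^k\le Cr^k$.

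By \eqref{eqn:crude}, the exceptional nodes contribute at most $CA_0e^{N(w-\delta)}r^k$ to $\nu(A)$.

{\bf Step 4.} The other nodes.

For these nodes, Lemma \ref{lem:side} applies at every $z\in A_Q$ with $E=4e(Q)$. Put
\[
\rho_*=\min(\rho_1,e^{-w/\gamma_1}),\qquad\rho=\max(E^{1/4n},\rho_*).
\]

Suppose first that $\rho>\rho_*$. Then $w'=w-\gamma_1\log(1/\rho)$ lies in $[0,w-\delta]$. By \eqref{eqn:gain}, $\theta(\cdot,\rho r_Q)\ge-\max(w',w_0)$ on $A_Q$. Cover $A_Q$ by $C\rho^{-n}$ subsets of diameter $\rho r_Q/\Lambda$. The induction hypothesis and $\rho^{4n}=4e(Q)$ give
\[
\nu(A_Q)\le C\rho^{-4}A_0e^{Nw'}r_Q^k\le CA_0e^{Nw}\rho_1^{N\gamma_1-4-4n}\,e(Q)\,r_Q^k .
\]

Suppose next that $\rho=\rho_*$. Then $\theta(\cdot,\rho_*r_Q)\ge-w_0$ on $A_Q$. By \eqref{eqn:curv},
\[
\int_{A_Q}|\Rm|^2\le C\rho_*^{-n-2}e(Q)\,r_Q^k .
\]
The second part of $\nu(A_Q)$ vanishes unless $r_Q<s/\rho_*$, and it is at most $C(r_Q/s)^4r_Q^k$. Summed one generation at a time, these parts add up to at most $C\rho_*^{-4}r^k$.

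Adding everything and using \eqref{eqn:sum}, we obtain
\[
\Phi(w)\le A_0e^{Nw}\big(Ce^{-N\delta}+C\rho_1^{N\gamma_1-4-4n}\big)+Ce^{Cw}.
\]
Since $w>2w_0$, this is at most $A_0e^{Nw}$ when $N$ is large. This proves \eqref{eqn:Phi}.

To finish, note that $\theta(x,1)\ge\log v-C$ on $B_1(p)$. Cover this ball by boundedly many subsets of diameter $1/\Lambda$. Then \eqref{eqn:Phi} gives $\nu(B_1(p))\le Cv^{-N}$. Since $r_h\ge cr_x$, this proves \eqref{eqn:main} and \eqref{eqn:mink} for oriented $M$.

If $M$ is not orientable, apply \eqref{eqn:main} to the orientation cover. The unit ball about a lift of $p$ projects onto $B_1(p)$ and has volume at least $v$. \qed

\end{document}
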